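\documentclass[11pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[cm]{fullpage}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{ques}[proposition]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
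\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\tO}{\widetilde\Omega}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{\bf Global controllability of the Navier--Stokes equations\\ by sliding a small piece of the wall}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a viscous incompressible fluid in a closed container can be driven from any state of finite energy to any smooth trajectory, in any positive time, by a purely tangential motion of an arbitrarily small piece of the wall. No fluid enters or leaves, and the no-slip condition holds on the rest of the boundary. The container is any smooth bounded domain in dimension two or three. The same conclusion holds with a single scalar control acting on the normal velocity. The proof couples a one-dimensional moment problem with a Lebeau--Robbiano iteration. The moments are those of the Reynolds stress of short waves attached to the wall, and they supply the missing component of the control.
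\end{abstract}

\tableofcontents

\section{Introduction and main results}
\subsection{System under study}
Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded connected open set with $C^\infty$ boundary and \emph{inward} unit normal $\nu$. Let $\Gamma\subset\pa\Omega$ be nonempty and relatively open. We consider
\begin{equation}\label{NS}
\begin{cases}
\pa_tu-\Delta u+(u\cdot\nabla)u+\nabla p=f,\quad \dv u=0&\text{in }(0,T)\times\Omega,\\
u=g&\text{on }(0,T)\times\pa\Omega,\\
u(0)=u_0&\text{in }\Omega .
\end{cases}
\end{equation}
The force $f$ is smooth and given. The control $g$ is supported in $\Gamma$. The datum $u_0$ belongs to the space $H$ of divergence-free $L^2$ fields tangent to $\pa\Omega$. A \emph{smooth trajectory} is a field $\bar u\in C^\infty([0,T]\times\overline\Omega)$ that solves the first two lines of \eqref{NS} with $g=0$. Examples are $\bar u=0$ when $f=0$, and any steady state when $f=f(x)$.

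\begin{definition}
System \eqref{NS} is \emph{globally controllable in small time} by a class of controls if the following holds. For all $T>0$, all $u_0\in H$ and all smooth trajectories $\bar u$, there are a control $g$ in the class and a Leray solution of \eqref{NS} with $u(T)=\bar u(T)$.
\end{definition}

The global controllability of \eqref{NS} was raised by J.-L.~Lions \cite{Lions}. We study it under either of two constraints: $g\cdot\nu=0$, which describes a sliding wall, or $g=h\nu$, which describes blowing and suction. The first constraint excludes the mechanism behind the published global results, which is to flush the fluid out of the domain.

\subsection{State of the art}
The literature closest to our problem falls into four groups.
\begin{itemize}
\item Local controllability with unconstrained controls: \cite{Ima,FGIP}.
\item Local controllability by interior forces with vanishing components: \cite{FGIP2,CL}.
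\item Global results with unconstrained controls: \cite{Cor,FI,CMS,GIP,CMSZ}.
\item Tangential or normal boundary controls near an equilibrium: \cite{BLT,CMR,CE}.
\end{itemize}
For large data, Fursikov and Imanuvilov \cite{FI} control the whole velocity on the whole boundary. Coron, Marbach and Sueur \cite{CMS}, after Coron \cite{Cor}, allow an uncontrolled wall with a Navier slip condition, provided $\Gamma$ meets every component of $\pa\Omega$. With a no-slip wall, the results of \cite{GIP,CMSZ} concern special geometries and need an additional small force distributed in the fluid. In all these works the fluid crosses the control region, and every component of the control is used.

With constrained boundary controls, Barbu, Lasiecka and Triggiani \cite{BLT} study local stabilization by tangential feedback. In a periodic plane channel, with normal control on an entire wall, Chowdhury, Mitra and Renardy \cite{CMR} prove null controllability of the Stokes system apart from its uncontrollable mean flow. Chowdhury and Ervedoza \cite{CE} act on that mean flow through the nonlinearity and obtain local stabilization at any rate. We know of no published small-time global result under either constraint, even for $d=2$ and $\Gamma=\pa\Omega$.

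Our argument for small data resembles in outline the method of Hern\'andez-Santamar\'ia, Majumdar and de Teresa \cite{HMT} for degenerate parabolic systems, which goes back to \cite{BBGO}. To control with few inputs from a small part of the boundary, they separate variables along the boundary, solve a one-dimensional moment problem \cite{FR} with an explicit cost, and conclude by the iteration of Lebeau and Robbiano \cite{LR}. Like them, we conclude by such an iteration. Here, however, the variables are separated only in a thin layer, where every smooth domain looks like a product. And the moment problem is quadratic in the control.

\subsection{Statement of the main results}
\begin{theorem}\label{thT}
For every $\Omega$ and $\Gamma$ as above, system \eqref{NS} is globally controllable in small time by controls $g\in C_c^\infty((0,T)\times\Gamma)$ with $g\cdot\nu=0$.
\end{theorem}

\begin{theorem}\label{thN}
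The same holds for controls $g=h\nu$, where $h\in C_c^\infty((0,T)\times\Gamma)$ is scalar and $\int_\Gamma h(t)=0$.
\end{theorem}

\begin{remark}
\leavevmode
\begin{itemize}
\item There is no condition on the size of $u_0$, on the topology of $\Omega$, or on the position of $\Gamma$.
\item For $d=2$ the Leray solution is unique, and both theorems use one scalar control. For $d=3$, as in \cite{CMS}, we construct one Leray solution that reaches the target. We do not claim that it is unique.
\item The only controllability result we import is the linear Theorem~\ref{thFGIP}.
\end{itemize}
\end{remark}

\subsection{Strategy of the proof}
\begin{itemize}
\item A wave of length $\e$ travelling along the wall is governed by differential equations in the normal variable. The moment of order $0$ of its Reynolds stress acts on the outer flow as a slip velocity. The moment of order $1$ is the flux of a jet along the wall, and its divergence acts as a normal velocity. Propulsion and pumping by such waves are familiar in fluid mechanics \cite{Tay,HF}.
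\item For small data, we prescribe these moments at a cost polynomial in $1/\e$, by a second-order expansion as in \cite{CC,CE}. Dissipation removes the error, and a Lebeau--Robbiano iteration gives exact controllability.
\item For large data, a single jet with a large flux is beyond our estimates. We stack many jets at widely separated scales, in the manner of Nash \cite{Nash}. Their fluxes add up, while the constant that governs their stability is only the largest of the individual constants. An impermeable wall can thus imitate any inflow and outflow. This step, Proposition~\ref{relax}, is the heart of the paper. Fast oscillations are also used to enlarge a set of controls in \cite{AS}.
\item The flow to be imitated comes from the return method \cite{Cor} and slips along the uncontrolled wall. We restore the no-slip condition through Rayleigh's steady streaming \cite{Ray,Ril}. It is driven from $\Gamma$ by potential flows, obtained by Runge approximation as in \cite{GH}. Their frequencies are lacunary, a device borrowed from \cite{BP}.
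\end{itemize}

\subsection{Paper organization}
Section~\ref{s2} fixes the framework. Section~\ref{s3} solves the one-dimensional problem. Sections~\ref{s4} and~\ref{s5} apply it to small and to large data. The theorems are proved in Section~\ref{s6}, and Section~\ref{s7} contains comments and questions. Two computations are in the appendix.

\section{Functional framework and well-posedness}\label{s2}
\paragraph{Geometry.} Let $z=\operatorname{dist}(x,\pa\Omega)$. It is smooth in a collar $\{z\le z_0\}$, where we set $\nu=\nabla z$ and $v_{\tan}=v-(v\cdot\nu)\nu$. Functions on $\pa\Omega$ are extended to the collar as constants along normals. We fix a cutoff $0\le\rho(z)\le1$, equal to $1$ near $0$ and supported in $[0,z_0)$. The gradient and divergence on $\pa\Omega$ are $\nabla_\pa$ and $\dv_\pa$. Our conventions are $(\nabla v)_{ij}=\pa_iv_j$ and $(\dv M)_j=\sum_i\pa_iM_{ij}$.

After shrinking $\Gamma$, we may assume that it is a box in coordinates $y_1,\dots,y_{d-1}$ defined near $\overline\Gamma$. Fix a nonempty open set $\Gamma_0\Subset\Gamma$, and $0\le\chi_*\in C_c^\infty(\Gamma_0)$ with integral $1$. Pushing a small part of $\Gamma_0$ outwards gives a smooth domain $\tO\supset\Omega$. It coincides with $\Omega$ near each point of $\pa\Omega\setminus K$, for some compact $K\subset\Gamma_0$. Fix a ball $\omega\Subset\tO\setminus\overline\Omega$.

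\paragraph{Controls.} We prove both theorems at once. The index $\iota=0$ refers to normal controls and $\iota=1$ to tangential controls. Let
\[
\Pi_0v=v_{\tan},\qquad \Pi_1v=(v\cdot\nu)\nu,\qquad
\cU_\iota(I)=\Big\{g\in C_c^\infty(I\times\Gamma):\ \Pi_\iota g=0,\ \int_{\pa\Omega}g(t)\cdot\nu=0\Big\},
\]
where $I$ is an open time interval. For a tangent field $G$ on $\pa\Omega$, set $\cB_0G=G$ and $\cB_1G=(\dv_\pa G)\nu$.

\paragraph{Solutions.} Let $\mathcal V$ be the space of divergence-free fields in $C_c^\infty(\Omega)$. Its closures in $L^2$ and $H^1$ are $H$ and $V$, and $\mathbb P$ is the orthogonal projector onto $H$. We write $\|\cdot\|$ for the $L^2(\Omega)$ norm, $\|v\|_V=\|\nabla v\|$, and $\equiv$ for equality modulo gradients. Hardy's inequality gives $\eta_0>0$ such that
\begin{equation}\label{hardy}
\eta_0\|v/z\|\le\tfrac14\|\nabla v\|,\qquad v\in H_0^1(\Omega).
\end{equation}
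Put $\cN(u)=\pa_tu-\Delta u+(u\cdot\nabla)u$. If $u_a$ is smooth and divergence-free with trace $g$, then $u=u_a+r$ solves \eqref{NS} when
\begin{equation}\label{eqr}
\pa_tr-\Delta r+(u_a\cdot\nabla)r+(r\cdot\nabla)(u_a+r)\equiv f-\cN(u_a).
\end{equation}
We call $u$ a \emph{Leray solution} if $r\in C_w(\overline I;H)\cap L^2(I;V)$ solves \eqref{eqr} weakly and satisfies the energy inequality from the initial time. This does not depend on the choice of $u_a$. Leray solutions exist by Galerkin's method and can be concatenated.

Fix the target $\bar u$ and set $\cL y=\pa_ty-\Delta y+(\bar u\cdot\nabla)y+(y\cdot\nabla)\bar u$. Let $X$ be the space of divergence-free fields in $L^2(I;H^2)\cap H^1(I;L^2)\cap C(\overline I;H^1)$, with the sum of the three norms. We use the following classical facts \cite{Tem,Gal,Tem2}, with constants independent of $I\subset(0,T)$.
\begin{itemize}
\item[(F1)] The stationary Stokes problem defines a linear operator $\cR(\zeta,h)$, bounded from $H^m(\Omega)\times H^{m+1/2}(\pa\Omega)$ to $H^{m+1}(\Omega)$ for all $m\ge0$. The field $\cR(\zeta,h)$ has divergence $\zeta$ and trace $h+\lambda\chi_*\nu$, where $\lambda=-\int_\Omega\zeta-\int_{\pa\Omega}h\cdot\nu$.
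\item[(F2)] For $y_0\in V$ and $F\in L^2(I\times\Omega)$, the problem $\cL y\equiv F$ with zero trace and initial value $y_0$ has a unique solution, and $\|y\|_X\le C(\|y_0\|_V+\|F\|_{L^2})$. Also $\|(a\cdot\nabla)b\|_{L^2(I\times\Omega)}\le C\|a\|_X\|b\|_X$.
\item[(F3)] If $F=0$, then after a time $s\le1$ each $C^k$ norm of $y$ and of its normalized pressure is at most $C_ks^{-p_k}\|y_0\|$. The same holds, backwards in time, for the adjoint system
\begin{equation}\label{adj}
-\pa_t\varphi-\Delta\varphi-(\bar u\cdot\nabla)\varphi+(\nabla\bar u)\varphi+\nabla\pi=0,\qquad\dv\varphi=0,\qquad\varphi|_{\pa\Omega}=0 .
\end{equation}
\item[(F4)] Data in $V$ give solutions of \eqref{eqr} in $X$ for a short time. Solutions in $X$ are smooth on $\overline\Omega$ after the initial time.
\end{itemize}
For solutions of \eqref{adj} we write $\cO\varphi=\pa_\nu\varphi-\pi\nu$ on $\pa\Omega$. If $y\in X$ and $\cL y\equiv F$, integration by parts gives
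\begin{equation}\label{dual}
\frac d{dt}\int_\Omega y\cdot\varphi=\int_\Omega F\cdot\varphi+\int_{\pa\Omega}y\cdot\cO\varphi .
\end{equation}

\begin{theorem}[\cite{FGIP}]\label{thFGIP}
Extend $\bar u$ by zero to $\tO$. There is $C$ with the following property. For every $I\subset(0,T)$ of length $\tau\le1$ and every $Y_0\in H(\tO)$, some $h$ with $\|h\|_{L^2(I\times\omega)}\le e^{C/\tau^4}\|Y_0\|_{L^2}$ steers the system $\cL Y\equiv\mathbf 1_\omega h$, $\dv Y=0$, $Y|_{\pa\tO}=0$ from $Y_0$ to $0$ on $I$.
\end{theorem}
This is the dual form of the Carleman estimate \cite[Theorem~1]{FGIP}. It applies because the extension of $\bar u$ and its time derivative are bounded. The cost comes from the weights $t^{-4}(\tau-t)^{-4}$ and the condition $s\ge C(\tau^4+\tau^8)$ on the large parameter. Any other power of $\tau$ would serve equally well below.

\section{A one-dimensional moment problem}\label{s3}
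\subsection{Profiles}
A \emph{profile} is a smooth function $F(t,x,\theta,Z)$, with $\theta\in\mathbb T=\R/2\pi\mathbb Z$ and $Z\ge0$. We require that it vanishes for $(t,x)$ outside a compact subset of $I\times\{0\le z<z_0\}$, and that all its derivatives decay exponentially in $Z$. Its mean in $\theta$ is $\av F$. Given a phase $\phi$ on the boundary, put $\xi=\nabla\phi$, so that $\xi\cdot\nu=0$, and
\[
[F](t,x)=F\Big(t,x,\frac t{\e^2}+\frac{\phi(x)}\e,\frac z\e\Big),\qquad D=\xi\,\pa_\theta+\nu\,\pa_Z .
\]
Then $\nabla[F]=\e^{-1}[DF]+[\nabla_xF]$. Since $z[F]=\e[ZF]$, \eqref{hardy} gives
\begin{equation}\label{negl}
\|[F]\|+\e^{-1}\|[F]\|_{V'}\le C\e^{1/2}\quad\text{uniformly in }t .
\end{equation}
Until the end of Section~\ref{s5}, $\phi$ is one of the $2(d-1)$ phases $\phi_l\in\{y_i,-2y_i\}$, and $x$ ranges over the part of the collar above $\overline\Gamma$. There $\xi_l\ne0$, and $\xi_l\pm\xi_m\ne0$ for $l\ne m$. Let $k=|\xi|$, fix $0<\mu<\min k$, and set
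\[
\cH^s=\{F:\ e^{\mu Z}F\in H^s(\mathbb T\times\R_+)\},\qquad \cS(W,P)=\pa_\theta W-(D\cdot D)W+DP .
\]

\subsection{The linear problem on the half-line}
\begin{lemma}\label{cell}
Let $s\ge1$ be an integer and $(F,G)\in\cH^s\times\cH^{s+1}$. There is a unique $(W,P)\in\cH^{s+2}\times\cH^{s+1}$ with
\[
\cS(W,P)=F,\qquad D\cdot W=G,\qquad W|_{Z=0}\text{ independent of }\theta .
\]
The solution operator is bounded and smooth in $x$. We write $W=\cG(F,G)$.
\end{lemma}
\begin{proof}
Expand in Fourier series in $\theta$. The mode $0$ reads $-W''+\nu P'=F$, $\nu\cdot W'=G$. It is solved uniquely by integration from $Z=\infty$.

For the mode $j\neq0$, use the variable $|j|Z$, and divide $F$ by $j^2$ and $P,G$ by $|j|$. With $\beta^2=k^2+i/j$, $\re\beta\ge k$ and $D=\pm i\xi+\nu\pa_Z$, we get
\[
(\beta^2-\pa_Z^2)W+DP=F,\qquad D\cdot W=G,\qquad W(0)=0 .
\]
Let $R_\beta$ be the Dirichlet inverse of $\beta^2-\pa_Z^2$, with kernel $(e^{-\beta|Z-Z'|}-e^{-\beta(Z+Z')})/2\beta$. Applying $D\cdot$ to the first equation shows that any solution has the form
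\[
P=R_k\big((\beta^2-\pa_Z^2)G-D\cdot F\big)+\lambda e^{-kZ},\qquad W=R_\beta(F-DP).
\]
For such a pair, $D\cdot W-G$ is a multiple of $e^{-\beta Z}$. It vanishes if and only if $\nu\cdot W'(0)=G(0)$. In this equation $\lambda$ has coefficient $k/(k+\beta)\ne0$, so it is determined.

Both $R_k$ and $R_\beta$ gain two derivatives in Sobolev spaces with weight $e^{\mu Z/|j|}$, uniformly in $j$. Undoing the scaling and summing over $j$ gives the bound. Finally, the inverse of a smooth family of isomorphisms is smooth.
\end{proof}

\begin{lemma}\label{wave}
There is a real solution $W^\iota$ of $\cS(W^\iota,P^\iota)=0$, $D\cdot W^\iota=0$, smooth in $x$, with values in $\operatorname{span}(\xi,\nu)$ and only the modes $e^{\pm i\theta}$, such that
\begin{equation}\label{mom}
\Pi_\iota W^\iota|_{Z=0}=0,\qquad\int_0^\infty Z^\iota\av{(W^\iota\cdot\nu)W^\iota_{\tan}}\,dZ=\xi .
\end{equation}
\end{lemma}
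\begin{proof}
Let $\beta=\sqrt{k^2+i}$. If $\psi$ is a combination of $e^{-kZ}$ and $e^{-\beta Z}$, then
\begin{equation}\label{psi}
W=\re\big(e^{i\theta}(\psi\nu+ik^{-2}\psi'\xi)\big)
\end{equation}
solves the equations. Indeed, $e^{-kZ}$ gives a harmonic $D$-gradient, and $e^{-\beta Z}$ gives a solution without pressure. Take $\psi=\beta e^{-kZ}-ke^{-\beta Z}$ if $\iota=0$, and $\psi=e^{-\beta Z}-e^{-kZ}$ if $\iota=1$. The boundary condition holds. By Appendix~\ref{A1}, the moment is a positive multiple of $\xi$, and we normalize.
\end{proof}

\subsection{Waves of finite amplitude}
\begin{proposition}\label{nlcell}
There are $c_0>0$ and a family $(\mathbb W,\mathbb Q)(c,x)$, $|c|\le c_0$, smooth with values in every $\cH^s$ and zero for $c=0$, such that
\[
\cS(\mathbb W,\mathbb Q)+(\mathbb W\cdot D)\mathbb W=0,\qquad D\cdot\mathbb W=0,\qquad\av{\mathbb W}\cdot\nu=0 .
\]
Moreover $\Pi_\iota\mathbb W|_{Z=0}$ does not depend on $\theta$, and
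\begin{equation}\label{nlmom}
\av{\mathbb W}|_{Z=0}=-c^2\xi\quad\text{if }\iota=0,\qquad\int_0^\infty\av{\mathbb W}\,dZ=-c^2\xi\quad\text{if }\iota=1 .
\end{equation}
\end{proposition}
\begin{proof}
For $s\ge3$, the quadratic map $W\mapsto\cG((W\cdot D)W,0)$ is bounded from $\cH^s$ to $\cH^{s+1}$. For small real $a$, the implicit function theorem in $\cH^3$ therefore solves
\[
W=aW^\iota-\cG((W\cdot D)W,0),
\]
with $W=aW^\iota+O(a^2)$. The equation then gives smoothness in $(a,x)$ with values in every $\cH^s$, on the same range of $a$. By uniqueness and reflection, $W$ takes values in $\operatorname{span}(\xi,\nu)$.

Averaging the equations gives $\av W\cdot\nu=0$ and $\pa_Z\av W=\av{(W\cdot\nu)W_{\tan}}$. So the left-hand side of \eqref{nlmom} equals $-\int Z^\iota\av{(W\cdot\nu)W_{\tan}}\,dZ$ in both cases. By \eqref{mom} this is $-a^2m(a,x)\xi$, with $m$ smooth and $m(0,x)=1$. Take $c=a\sqrt m$ as the new parameter.
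\end{proof}

\subsection{Decomposition of boundary data}
\begin{lemma}\label{dec}
Let $g\in C_c^\infty(I\times\Gamma)$ satisfy $\int_{\pa\Omega}g(t)\cdot\nu=0$. There are $c_l\in C_c^\infty(I\times\Gamma)$ such that
\[
g-\cB_\iota G\in\cU_\iota(I),\qquad G=\sum_lc_l^2\,\xi_l .
\]
If $I=(0,\tau/2)$, $\tau\le1$, and $g$ is supported in $[\tau/8,3\tau/8]\times\overline{\Gamma_0}$, then $\|c_l\|_{C^m}\le C_m(\tau^{-m}+\|g\|_{C^m})$.
\end{lemma}
\begin{proof}
For $\iota=0$ take $G=g_{\tan}$. For $\iota=1$ solve $\dv_\pa G=g\cdot\nu$ with compact support in the box $\Gamma$. This is done by successive integrations in the coordinates, with bounds in $C^m$. Write $G=\sum G_i\nabla_\pa y_i$, and let $\chi\in C_c^\infty(I\times\Gamma)$ equal $1$ on the support of $G$. Then
\[
G_i\nabla_\pa y_i=(\chi+G_i/4)^2\,\nabla_\pa y_i+\tfrac12(\chi-G_i/4)^2\,\nabla_\pa(-2y_i).\qedhere
\]
\end{proof}

\section{Controllability near the target}\label{s4}
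We translate time so that the interval under study starts at $0$. Constants do not depend on this translation.

\subsection{Approximate solution of the moment problem}
By \eqref{dual}, a boundary datum $g$ acts only through the moments $\iint g\cdot\cO\varphi$. We reproduce them with admissible controls.

\begin{lemma}\label{quad}
Let $n\ge3$ and $N\ge2$ be integers. There are $m$ and $C$ with the following property. Let $I=(0,\tau/2)$ and $g$ be as in the last sentence of Lemma~\ref{dec}, let $A=\tau^{-m}+\|g\|_{C^m}$, and let $0<\e<1$. Then there are a divergence-free $w\in C_c^\infty(I\times\overline\Omega)$ with trace in $\cU_\iota(I)$, and $g_2\in\cU_\iota(I)$, such that
\begin{gather}
\|w\|_{C^n}+\|g_2\|_{C^n}\le CA^2\e^{-2n-4},\qquad\|\mathbb P\cL w\|_{L^2(I\times\Omega)}\le CA\e^N,\label{q1}\\
\Big|\iint_{I\times\Omega}w\otimes w:\nabla\varphi+\iint_{I\times\pa\Omega}(g_2-g)\cdot\cO\varphi\Big|\le CA^2\e\,\|\varphi\|_{C^3}\label{q2}
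\end{gather}
for every smooth solution of \eqref{adj} on $\overline I$.
\end{lemma}
\begin{proof}
\textbf{Step 1. The waves.} For each phase,
\[
\cL[W]+\e^{-1}\nabla[P]=\e^{-2}[\cS(W,P)]+\e^{-1}[\cL_1W+\nabla_xP]+[\cL W],
\]
where $\cL_1=\bar u\cdot D-D\cdot\nabla_x-\nabla_x\cdot D$, and the last $\cL$ acts on $(t,x)$. Take $c_l$ and $G$ from Lemma~\ref{dec}. Let $(W_{l,0},P_{l,0})=\rho c_l(W_l^\iota,P_l^\iota)$ and $W_{l,-1}=0$. For $1\le j\le J$ define
\[
W_{l,j}=-\cG\big(\cL_1W_{l,j-1}+\nabla_xP_{l,j-1}+\cL W_{l,j-2},\ \dv_xW_{l,j-1}\big),
\]
with pressure $P_{l,j}$. These correctors contain only the modes $e^{\pm i\theta}$, so they vanish at $Z=0$. Set
\[
w^\sharp=\e^{-(1+\iota)/2}\sum_l\sum_{j=0}^J\e^j[W_{l,j}],\qquad w=w^\sharp-\cR(\dv w^\sharp,0).
\]
The sums telescope in the equation and in the divergence, and each derivative costs at most $\e^{-2}$. For $J$ large, we obtain $\|w-w^\sharp\|_{C^n}\le CA\e^N$ and the bounds on $w$ in \eqref{q1}. The trace of $w$ is in $\cU_\iota(I)$. For $\iota=1$ this uses that $w^\sharp\cdot\nu=0$ on $\pa\Omega$, so that $\lambda=0$ in (F1). It suffices to prove \eqref{q2} with $w^\sharp$ in place of $w$.

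\textbf{Step 2. The adjoint state near the wall.} Let $\sigma=\pa_\nu\varphi$ and $\sigma'=\pa_\nu^2\varphi$ on $\pa\Omega$. Since $\varphi$ vanishes there,
\[
\nabla\varphi=\nu\otimes\sigma+z(\nu\otimes\sigma'+\nabla_\pa\sigma)+O(z^2\|\varphi\|_{C^3}).
\]
Taking the matrix trace gives $\sigma\cdot\nu=0$ and $\sigma'\cdot\nu=-\dv_\pa\sigma$. On $\pa\Omega$, \eqref{adj} reduces to $\nabla\pi=\Delta\varphi=\sigma'+(\Delta z)\sigma$. Hence
\begin{equation}\label{tay}
\nabla\varphi=\nu\otimes\sigma+z\,\mathcal D\sigma+z\,\nu\otimes\nabla_\pa\pi+O(z^2\|\varphi\|_{C^3}),
\end{equation}
where $\mathcal D$ is a fixed first-order differential operator on $\pa\Omega$. Also $\|\nabla_\pa\pi\|_{C^1}\le C\|\varphi\|_{C^3}$.

\textbf{Step 3. The moments.} We claim that, for any tangent field $b$ on $\pa\Omega$,
\begin{equation}\label{rey}
\int_\Omega z^\iota(w^\sharp\cdot\nu)\,w^\sharp\cdot b=\int_{\pa\Omega}G\cdot b+O(A^2\e\|b\|_{C^1}).
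\end{equation}
Use normal coordinates and $z=\e Z$. Dropping the terms with $j\ge1$, and freezing the slow variable and the Jacobian at $z=0$, costs $O(\e)$. The products with a nonzero phase $\pm\phi_l\pm\phi_m$ are $O(\e)$, by one integration by parts on $\pa\Omega$. The others give $\sum c_l^2\xi_l$ by \eqref{mom}. This proves \eqref{rey}. Note also that $\int_\Omega z^{\iota+1}|w^\sharp|^2\le CA^2\e$.

If $\iota=0$, apply \eqref{rey} to $b=\sigma$, and note that $G\cdot\sigma=\cB_0G\cdot\cO\varphi$. So $g_2=g-\cB_0G$ gives \eqref{q2}.

If $\iota=1$, integration in $z$ and by parts on $\pa\Omega$ gives the exact identity
\[
\int_\Omega w^\sharp\otimes w^\sharp:(\nu\otimes\sigma+z\mathcal D\sigma)=\int_{\pa\Omega}s_\e\cdot\sigma .
\]
Here $s_\e\in C_c^\infty(I\times\Gamma)$ does not depend on $\varphi$, and $\|s_\e\|_{C^n}\le CA^2\e^{-2n-4}$. As $\sigma$ is tangent, we may take $s_\e$ tangent. Apply \eqref{rey} to $b=\nabla_\pa\pi$, and note that $\int G\cdot\nabla_\pa\pi=\int\cB_1G\cdot\cO\varphi$. By \eqref{tay}, $g_2=g-\cB_1G-s_\e$ gives \eqref{q2}.
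\end{proof}

\subsection{Control followed by dissipation}
The difference $y=u-\bar u$ solves $\cL y+(y\cdot\nabla)y\equiv0$.

\begin{proposition}\label{step}
For each $n\ge3$ there are $\eta_n>0$ and $L_n>1$ with the following property. Let $L\ge L_n$, $\delta=e^{-L}$, $\tau=L^{-1/5}$ and $\|y_0\|_V\le\delta$. Then some $g\in\cU_\iota((0,\tau))$ gives a solution $y$ with
\[
y(0)=y_0,\qquad\|g\|_{C^n}+\|y\|_X\le\delta^{1/4},\qquad\|y(\tau)\|_V\le\delta^{1+\eta_n}.
\]
\end{proposition}
\begin{proof}
Take $N=10(2n+5)$ and $m$ from Lemma~\ref{quad}. Set $\e=\delta^{1/N}$ and $\kappa=\e^{1/(4m+4)}$. As $L\to\infty$, both $e^{C/\tau^4}$ and the powers of $1/\tau$ are $\delta^{-o(1)}$.

\textbf{Step 1. An unconstrained control.} Solve $\cL Y\equiv0$ from $y_0/\delta$ with zero trace up to time $\tau/6$. Extend the state by zero, apply Theorem~\ref{thFGIP} on $(\tau/6,\tau/3)$, and restrict to $\Omega$. We obtain $Y\in X$ with $\cL Y\equiv0$, and $Y=0$ for $t\ge\tau/3$. Its trace $g^*$ has zero flux, is supported in $[\tau/6,\tau/3]\times K$, and satisfies $\|g^*\|_{L^\infty L^2}\le\delta^{-o(1)}$.

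Multiply the components of $g^*$, in a smooth orthonormal frame containing $\nu$, by the surface density. Mollify them at scale $\kappa$ in time and in the coordinates of $\Gamma$, and divide by the density. The result $g^\kappa$ still has zero flux, and
\begin{equation}\label{moll}
\|g^\kappa\|_{C^m}\le\delta^{-o(1)}\kappa^{-m-1},\qquad\Big|\iint(g^\kappa-g^*)\cdot b\Big|\le\delta^{-o(1)}\kappa\|b\|_{C^1}.
\end{equation}
Apply Lemma~\ref{quad} to $g^\kappa$, for which $A\le\delta^{-o(1)}\e^{-1/4}$. Let $v$ solve
\[
\cL v\equiv-(w\cdot\nabla)w,\qquad v|_{\pa\Omega}=g_2,\qquad v(0)=y_0/\delta .
\]
By \eqref{q1}, (F1) and (F2), $\|w\|_{C^n}+\|g_2\|_{C^n}+\|w\|_X+\|v\|_X\le\delta^{-1/8}$ for large $L$.

\textbf{Step 2. Dissipation.} Let $\varphi$ solve \eqref{adj} with $\varphi(3\tau/4)\in V$ of unit $L^2$ norm. By \eqref{dual},
\[
\int_\Omega(v\cdot\varphi)(3\tau/4)=\iint w\otimes w:\nabla\varphi+\iint(g_2-g^*)\cdot\cO\varphi .
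\]
The right-hand side involves only $t\le\tau/2$, where the $C^3$ norms of $\varphi$ and $\pi$ are at most $\delta^{-o(1)}$ by (F3). We use \eqref{q2} and \eqref{moll}, and then (F3) on $(3\tau/4,\tau)$. This gives $\|v(\tau)\|_V\le\delta^{-o(1)}(\kappa+\e^{1/2})$.

\textbf{Step 3. The remainder.} The field $y_a=\delta^{1/2}w+\delta v$ satisfies
\[
\cL y_a+(y_a\cdot\nabla)y_a\equiv\delta^{1/2}\,\mathbb P\cL w+\delta^{3/2}\big((w\cdot\nabla)v+(v\cdot\nabla)w\big)+\delta^2(v\cdot\nabla)v .
\]
The right-hand side is $O(\delta^{5/4})$ in $L^2$, and $\|y_a\|_X\le\delta^{3/8}$. By (F2) and a contraction, there is an exact solution $y$ with the same initial and boundary values and $\|y-y_a\|_X\le C\delta^{5/4}$. Since $w(\tau)=0$, any $\eta_n<1/(N(4m+4))$ works.
\end{proof}

\subsection{Lebeau--Robbiano approach}
\begin{proposition}\label{local}
There is $\delta_0>0$ such that, if $t_0\le T/2$ and $\|u(t_0)-\bar u(t_0)\|_V\le\delta_0$, then some $g\in\cU_\iota((t_0,T))$ gives a solution $u\in X$ with $u(T)=\bar u(T)$.
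\end{proposition}
\begin{proof}
Enlarge the $L_n$ so that they increase to infinity and
\[
\sum_{n\ge3}\frac{L_n^{-1/5}}{1-(1+\eta_n)^{-1/5}}<\frac T2 .
\]
Set $\ell_0=L_3$, $\delta_0=e^{-\ell_0}$, $n_j=\max\{n:L_n\le\ell_j\}$ and $\ell_{j+1}=(1+\eta_{n_j})\ell_j$. Then $n_j\to\infty$ and $\sum\ell_j^{-1/5}<T/2$.

Apply Proposition~\ref{step} with $(n,L)=(n_j,\ell_j)$ on consecutive intervals. Since $\sum e^{-\ell_j/4}<\infty$, the sum of the controls converges in every $C^n$. The concatenated $y$ belongs to $X$ and reaches $0$ before time $T$. We extend it by zero.
\end{proof}

\section{Removing one component of a large control}\label{s5}
In this section $U\in C^\infty(\overline I\times\overline\Omega)$ is any divergence-free field.

\begin{lemma}\label{layer}
After decreasing $c_0$, there is $C_1$ independent of $U$ with the following property. Let $c\in C_c^\infty(I\times\Gamma)$, $|c|\le c_0$, and $\xi=\xi_l$. There are divergence-free fields $b_\e\in C_c^\infty(I\times\overline\Omega)$ with $b_\e|_{\pa\Omega}+\cB_\iota(c^2\xi)\in\cU_\iota(I)$ such that, as $\e\to0$,
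\[
\|\cN(U+b_\e)-\cN(U)\|_{L^2(I;V')}\to0,\qquad\limsup\|zb_\e\|_\infty\le C_1\|c\|_\infty,
\]
and $b_\e\to0$ uniformly on $\{z\ge z_1\}$ for each $z_1>0$.
\end{lemma}
\begin{proof}
Let $(W_0,P_0)=(\mathbb W,\mathbb Q)(\e^{(1-\iota)/2}\rho c,x)$, and
\[
F_1=(U\cdot D-D\cdot\nabla_x-\nabla_x\cdot D+W_0\cdot\nabla_x)W_0+\nabla_xP_0 .
\]
Define $W_1$, with its pressure $P_1$, and $W_2,\dots,W_J$ by
\[
W_1=-\cG\big(F_1+(W_0\cdot D)W_1+(W_1\cdot D)W_0,\ \dv_xW_0\big),\qquad W_j=-\cG(0,\dv_xW_{j-1}).
\]
The first equation is solved by a Neumann series in $\cH^3$ when $c_0$ is small. This condition does not involve $U$. Regularity follows as in Proposition~\ref{nlcell}. All the $W_j$ are profiles supported where $\rho c$ is. They are $O(\e^{(1-\iota)/2})$ in every $\cH^s$, together with their derivatives in $(t,x)$.

Let $b^\sharp=\sum_{j=0}^J\e^{j-1}[W_j]$, so that $\dv b^\sharp=\e^{J-1}[\dv_xW_J]$. In the expansion of
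\[
\cN(U+b^\sharp)-\cN(U)+\nabla\big(\e^{-2}[P_0]+\e^{-1}[P_1]\big),
\]
the terms in $\e^{-3}$ and $\e^{-2}$ vanish by the choice of $W_0$ and $W_1$. The others have the form $\e^j[F]$ with $j\ge-1$. By \eqref{negl} they are $O(\e^{1/2})$ in $V'$.

On $\pa\Omega$ we have $\Pi_\iota b^\sharp=\sum\e^{j-1}\Pi_\iota\av{W_j}|_{Z=0}$, which does not oscillate. If $\iota=0$, the term $j=0$ is $-c^2\xi$ by \eqref{nlmom}. If $\iota=1$, the term $j=0$ vanishes. In that case $\pa_Z\av{W_1}\cdot\nu=-\dv_x\av{W_0}$ and \eqref{nlmom} give
\[
\av{W_1}\cdot\nu|_{Z=0}=\dv_x\int_0^\infty\av{W_0}\,dZ=-\dv_\pa(c^2\xi).
\]
In both cases $\Pi_\iota b^\sharp=-\cB_\iota(c^2\xi)+h_\e$, with $h_\e=O(\e^{(1+\iota)/2})$ in every $C^n$.

Set $b_\e=b^\sharp-\cR(\dv b^\sharp,h_\e)$. If $\iota=1$, the divergence theorem gives $\lambda=0$ in (F1). So the trace is as required in both cases. For $J$ large, the correction is $O(\e^{(1+\iota)/2})$ in $C^2$. As $\|b^\sharp\|=O(\e^{-\iota/2})$, it changes $\cN$ by $O(\e^{1/2})$ in $V'$. Finally, $z|b_\e|\le[Z|W_0|]+O(\e^{1/2})$ and $|W_0|\le C\|c\|_\infty e^{-\mu Z}$, which give the last two claims.
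\end{proof}

\begin{proposition}\label{relax}
Assume that the trace of $U$ is in $C_c^\infty(I\times\Gamma)$, and let $\eta>0$. There is a divergence-free $b\in C_c^\infty(I\times\overline\Omega)$ such that
\[
(U+b)|_{\pa\Omega}\in\cU_\iota(I),\qquad\|zb\|_\infty<\eta,\qquad\|\cN(U+b)-\cN(U)\|_{L^2(I;V')}<\eta .
\]
\end{proposition}
\begin{proof}
Apply Lemma~\ref{dec} to the trace of $U$. Replace each $c_l$ by $M$ copies of $c_l/\sqrt M$, which leaves $G$ unchanged. Choose $M$ so that every copy $c$ satisfies $|c|\le c_0$ and $C_1\|c\|_\infty<\eta/2$.

Apply Lemma~\ref{layer} once for each copy, each time to $U+b'$, where $b'$ is the sum of the layers already built. Suppose that $\|zb'\|_\infty<\eta$. Since $b'$ is bounded, $z|b'|<\eta/2$ on some set $\{z<z_1\}$. Outside this set, the new layer tends to zero uniformly. Hence $\|z(b'+b_\e)\|_\infty<\eta$ for small $\e$. The change of $\cN$ at each of the finitely many steps is as small as we wish. After the last step, $b|_{\pa\Omega}+\cB_\iota G\in\cU_\iota(I)$.
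\end{proof}

\section{Global controllability}\label{s6}
\subsection{Potential flows driven from the control region}
Let $\cQ$ be the space of functions $q$, smooth on the closure of $\tO$, with $\operatorname{supp}\Delta q\subset\omega$ and $\pa_\nu q=0$ on $\pa\tO$. They are harmonic in $\Omega$, and $\pa_\nu q=0$ on $\pa\Omega\setminus K$. Let $\cQ_I$ be the space of finite sums of products $\vartheta(t)q(x)$, with $\vartheta\in C_c^\infty(I)$ and $q\in\cQ$.

\begin{lemma}\label{runge}
The traces of $\cQ$ are dense in $C^\infty(\pa\tO)$. For each $x_0\in\tO\setminus\omega$, we have $\{\nabla q(x_0):q\in\cQ\}=\R^d$.
\end{lemma}
\begin{proof}
Let $\mathfrak m$ be a distribution on $\pa\tO$, or a directional derivative at $x_0$, that annihilates $\cQ$. We show that $\mathfrak m=0$. Fix $\varsigma\in C_c^\infty(\omega)$ with integral $1$. For smooth $F$, let $q_F$ solve $\Delta q_F=F-(\int_{\tO}F)\varsigma$ with zero Neumann data. Put $Q(F)=\mathfrak m(q_F)$.

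The distribution $Q$ vanishes on $\omega$, and $Q(\Delta p)=\mathfrak m(p)$ whenever $\pa_\nu p=0$ on $\pa\tO$. So $Q$ is harmonic, hence zero, in the connected set $\tO\setminus\operatorname{supp}\mathfrak m$.

In the second case, $Q$ is near $x_0$ a combination of derivatives of the Dirac mass. Since $\Delta Q=\mathfrak m$ has order at most one, $\mathfrak m=0$. In the first case, $Q(F)=\sum_{j\le n}Q_j(\pa_\nu^jF|_{\pa\tO})$ for some $n$. Take $p=\psi\operatorname{dist}(\cdot,\pa\tO)^{n+2}$ near the boundary, with $\psi$ arbitrary. This gives $Q_n=0$. By induction $Q=0$, and so $\mathfrak m=0$.
\end{proof}

For a function $q$ on $\pa\Omega$, with $\mathsf v=\nabla_\pa q$, define its \emph{streaming velocity}
\begin{equation}\label{S}
S(q)=-\tfrac14\nabla_{\mathsf v}\mathsf v-\tfrac12(\dv_\pa\mathsf v)\mathsf v=\Lambda(\mathsf v\otimes\mathsf v),\qquad\Lambda h=-\tfrac12\dv_\pa h+\tfrac18\nabla_\pa\operatorname{tr}h .
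\end{equation}
The derivatives here are covariant derivatives on $\pa\Omega$. Fix $\chi_0\in C^\infty(\pa\Omega;[0,1])$, equal to $0$ near $K$ and to $1$ near $\pa\Omega\setminus\Gamma_0$.

\begin{lemma}\label{lame}
Let $g\in C_c^\infty(I\times\pa\Omega)$ be tangent and, at each time, orthogonal in $L^2$ to the Killing fields of $\pa\Omega$. Then there are $q_1,\dots,q_d\in\cQ_I$ for which $\chi_0(\sum S(q_j)-g)$ is arbitrarily small in any given $C^n$.
\end{lemma}
\begin{proof}
Let $\operatorname{Def}Y$ be the symmetrized covariant derivative of a tangent field $Y$. The operator $\Lambda\operatorname{Def}$ is self-adjoint and elliptic. Since $d-1\le2$,
\[
\int_{\pa\Omega}\Lambda(\operatorname{Def}Y)\cdot Y=\int_{\pa\Omega}\tfrac12|\operatorname{Def}Y|^2-\tfrac18(\dv_\pa Y)^2\ge\tfrac14\int_{\pa\Omega}|\operatorname{Def}Y|^2 .
\]
Its kernel thus consists of the Killing fields. So $2\Lambda\operatorname{Def}Y=g$ has a solution $Y\in C_c^\infty(I\times\pa\Omega)$.

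Let $\vartheta\in C_c^\infty(I)$ equal $1$ on the time support of $Y$. Using Cartesian components, set $q_j=R\vartheta x_j+Y_j/R$. Then
\[
\sum_j\nabla_\pa q_j\otimes\nabla_\pa q_j=R^2\vartheta^2\,\mathrm{Id}+2\operatorname{Def}Y+O(R^{-2}).
\]
Since $\Lambda\,\mathrm{Id}=0$, we get $\sum S(q_j)=g+O(R^{-2})$ in $C^n$. Fix $R$ large. By Lemma~\ref{runge}, we can approximate each $q_j$ in $C^{n+2}$, near the support of $\chi_0$, by elements of $\cQ_I$.
\end{proof}

\subsection{A flushing trajectory with slip}
\begin{proposition}\label{flush}
Let $u_0\in V\cap C^\infty(\overline\Omega)$ and $u_1\in\mathcal V$. For every small $\tau$, with $I=(0,\tau)$, there are $U\in X$, smooth for $t>0$, and $q_1,\dots,q_d\in\cQ_I$ such that
\[
\cN(U)\equiv f,\qquad U(0)=u_0,\qquad\|U(\tau)-u_0-u_1\|\le C\tau .
\]
The trace of $U$ is in $C_c^\infty(I\times\pa\Omega)$ and equals $\sum S(q_j)$ on $\pa\Omega\setminus\Gamma_0$.
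\end{proposition}
\begin{proof}
\textbf{Step 1. Transport.} The flows of the fields $\nabla q$, $q\in\cQ$, preserve $\tO$. The set of points that some composition of these flows sends into $\omega$ is open and contains $\omega$. It is also closed in $\tO$, because by Lemma~\ref{runge} the orbit of any point outside $\omega$ is a neighbourhood of that point. So it is all of $\tO$.

Cover $\operatorname{supp}u_1$ by finitely many open sets $O_i$, each sent into $\omega$ by one composition. Run each composition forwards, pause, and run it backwards. This gives $v=\nabla q$, $q\in\cQ_{(0,1)}$, whose flow $\Phi_s$ is the identity near $s=0$ and $s=1$, and maps $O_i$ into $\omega$ during an interval $I_i$.

Let $\chi_i\in C_c^\infty(O_i)$ sum to $1$ on $\operatorname{supp}u_1$. Let $\vartheta_i$ pass smoothly from $0$ to $1$ within $I_i$. Extend $u_0$ smoothly to $\R^d$, and define
\[
m(s)=(\nabla\Phi_s^{-1})\,\Big(u_0+\sum_i\vartheta_i(s)\chi_iu_1\Big)\circ\Phi_s^{-1}.
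\]
Then $\pa_sm+(v\cdot\nabla)m+(\nabla v)m$ is supported in $\omega$, so it vanishes in $\Omega$. This operator maps gradients to gradients, and $\nabla v$ is symmetric. Hence $U^0=(\tau^{-1}v+\mathbb Pm)(t/\tau)$ satisfies
\[
\cN(U^0)\equiv(\mathbb Pm\cdot\nabla)\mathbb Pm-\Delta\mathbb Pm\quad\text{in }\Omega,
\]
which is bounded independently of $\tau$. Moreover $U^0=u_0$ near $t=0$, and $U^0=u_0+u_1$ near $t=\tau$.

\textbf{Step 2. The slip.} On $\pa\Omega\setminus K$ the field $U^0$ is tangent. The components of $\pa\Omega$ that do not contain $\Gamma$ are invariant under $\Phi_s$, so $m=0$ on them. There $U^0$ is a tangential gradient, hence orthogonal to Killing fields.

On the component containing $\Gamma$, a nonzero Killing field cannot vanish on an open set. So the form $\int\chi_*\mathsf k\cdot\mathsf k'$ is positive definite on the Killing fields of that component. We can therefore choose one, $\mathsf k(t)$, such that $g=U^0_{\tan}-\chi_*\mathsf k$ satisfies the hypothesis of Lemma~\ref{lame}. Set
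\[
U^1=U^0+\cR\Big(0,\chi_0\big(\textstyle\sum S(q_j)-g\big)\Big).
\]
This field has the required trace. Choosing the $q_j$ after $\tau$, we ensure that $\|U^1(t)\|_{W^{1,\infty}}\le C/\tau$ and $\|\mathbb P(\cN(U^1)-f)\|\le C$.

\textbf{Step 3. The exact solution.} Consider Galerkin approximations of \eqref{eqr}, with $u_a=U^1$ and $r(0)=0$. The energy estimate gives $\sup\|r\|^2+\int_0^\tau\|\nabla r\|^2\le C\tau^2$. With $E=\|\nabla r\|^2$, the usual $H^1$ estimate reads
\[
E'+\|\mathbb P\Delta r\|^2\le C(\tau^{-2}E+E^3+1).
\]
Hence $E(t)\le C_2+C\tau^2\sup_{[0,t]}E^2$. By continuity, $E\le2C_2$ for small $\tau$. In the limit $r\in X$, and $U=U^1+r$ is smooth for $t>0$ by (F4).
\end{proof}

\subsection{Restoring the no-slip condition}
From now on the phase is $\phi=0$, so that $\theta=t/\e^2$. We write $\curl a\times b=(b\cdot\nabla)a-(\nabla a)b$, and $\pa_\theta^{-1}$ for the primitive with zero mean.

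\begin{proposition}\label{stream}
Let $U\in C^\infty(\overline I\times\overline\Omega)$ be divergence-free. Assume that its trace is compactly supported in time and equals a finite sum $\sum S(q_j)$ on $\pa\Omega\setminus\Gamma_0$, with $q_j\in\cQ_I$. Then there are a smooth $w(t,x,\theta)$ with $\av w=0$, a constant $C_0$, and smooth divergence-free fields $u^\e$ such that
\[
|u^\e-\e^{-1}w|\le C_0+\frac{\eta_0}{2z},\qquad\|\cN(u^\e)-\cN(U)\|_{L^2(I;V')}\le C_0\e^{1/2}.
\]
Moreover $u^\e=U$ near the ends of $I$, and the trace of $u^\e$ is in $C_c^\infty(I\times\Gamma)$.
\end{proposition}
\begin{proof}
\textbf{Step 1. Lacunary oscillations.} Replacing each $q_j$ by $M$ copies of $q_j/\sqrt M$ does not change $\sum S(q_j)$. So we may assume that $\max_j\|\nabla_\pa q_j\|_\infty$ is as small as we wish. With $\chi=\chi_0\rho$ and $\beta_j=2^je^{i\pi/4}$, let
\[
w=\sum_j2^j\cos(4^j\theta)\nabla q_j,\qquad B_0=-\chi\sum_j2^j\re\big(e^{i4^j\theta-\beta_jZ}\big)\nabla_\pa q_j .
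\]
Then $(\pa_\theta-\pa_Z^2)B_0=0$. The sum $\sum_{j\ge1}2^jZe^{-2^jZ/\sqrt2}$ is bounded on $\R_+$. We can thus fix $M$ so that $Z|B_0|\le\eta_0/2$.

\textbf{Step 2. The ansatz.} For a profile $B$ with $B\cdot\nu=0$, let
\[
\Psi=-\int_Z^\infty B,\qquad\cT B=\dv_x(\nu\otimes\Psi-\Psi\otimes\nu).
\]
The field $[B]+\e[\cT B]=\e\dv[\nu\otimes\Psi-\Psi\otimes\nu]$ is divergence-free, and $\nu\cdot\cT B=-\dv_x\Psi$. On $\pa\Omega$ this is a tangential divergence. So there is a harmonic gradient $\mathcal JB(t,x,\theta)$ whose normal component on $\pa\Omega$ is $-\nu\cdot\cT B|_{Z=0}$. We take $u^\e=u^o+u^\ell$, where
\[
u^o=U+\e^{-1}w+v_1+\e v_2+\e^2v_3,\qquad u^\ell=\sum_{j=0}^2\e^{j-1}\big([B_j]+\e[\cT B_j]\big),
\]
\[
v_1=\mathcal JB_0,\qquad v_2=\mathcal JB_1-\mathbb P(\curl U\times\pa_\theta^{-1}w),\qquad v_3=-\mathbb P\pa_\theta^{-1}(\curl U\times v_1+\curl v_2\times w).
\]
The last primitive exists because $\av{v_1}=0$, $\curl v_2$ is odd in $\theta$, and $w$ is even. The tangent profiles $B_1$ and $B_2$, supported in $\operatorname{supp}\chi$, are chosen below. As $w$ and $v_1$ are harmonic gradients,
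\[
\cN(u^o)-\cN(U)\equiv\e^{-1}(\pa_\theta v_2+\curl U\times w)+(\pa_\theta v_3+\curl U\times v_1+\curl v_2\times w)+O(\e)\equiv O(\e).
\]

\textbf{Step 3. The layer.} Near $\operatorname{supp}\chi$ we have $w\cdot\nu=zw^\flat$, with $w^\flat$ smooth. Put
\begin{align*}
N&=Zw^\flat+\nu\cdot(U+v_1+\cT B_0),\\
F&=N\pa_ZB_0+((w+B_0)\cdot\nabla_x)B_0+(B_0\cdot\nabla)w+(\pa_\theta-\pa_Z^2)\cT B_0-(2\nu\cdot\nabla_x+\Delta z)\pa_ZB_0 .
\end{align*}
Up to terms $\e^j[F']$ with $j\ge-1$,
\[
\cN(u^o+u^\ell)-\cN(u^o)=\e^{-2}\big[(\pa_\theta-\pa_Z^2)B_1+F\big].
\]
Up to such a term, $\e^{-2}[(F\cdot\nu)\nu]$ is the gradient of $-\e^{-1}[\int_Z^\infty F\cdot\nu]$. Define $B_1$ by
\[
(\pa_\theta-\pa_Z^2)B_1=-F_{\tan},\qquad B_1-\av{B_1}=-\chi(v_1+\cT B_0)_{\tan}\quad\text{at }Z=0 .
\]
These are finitely many ordinary differential equations, one for each Fourier mode. Each has a unique decaying solution, and the mean satisfies
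\begin{equation}\label{B1}
\av{B_1}|_{Z=0}=\int_0^\infty Z\av F_{\tan}\,dZ .
\end{equation}
Finally let $B_2=-\chi(1-Z)e^{-Z}(v_2+\e v_3+\cT B_1|_{Z=0})_{\tan}$. Its integral in $Z$ vanishes, so $\cT B_2|_{Z=0}=0$. The two estimates now follow from Step~1 and \eqref{negl}. All the added terms vanish outside the time support of the $q_j$.

\textbf{Step 4. The trace.} On $\pa\Omega\setminus\Gamma_0$, our choices cancel every term of the trace except $U+\av{B_1}|_{Z=0}$. There $U\cdot\nu=0$ and $w^\flat=-\dv_\pa w$, so $N=-\int_0^Z\dv_\pa(w+B_0)$. The last two terms of $F$ have zero mean. Hence
\begin{equation}\label{meanF}
\av F_{\tan}=\av{\nabla_{w+B_0}(w+B_0)-\nabla_ww+N\pa_ZB_0}.
\end{equation}
By Appendix~\ref{A2}, the moment \eqref{B1} equals $-\sum S(q_j)=-U$. Thus the trace is supported in $\overline{\Gamma_0}$.
\end{proof}

\subsection{Stability}
\begin{lemma}\label{stab}
Fix $I$, $C_0$ and a smooth $w(t,x,\theta)$ with $\av w=0$. Let $u_a=\e^{-1}w+h$ be smooth and divergence-free, with trace compactly supported in time. Assume that
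\[
|h|\le C_0+\eta_0/z,\qquad\|f-\cN(u_a)\|_{L^2(I;V')}\le C_0\e^{1/2}.
\]
For $\e\le\e_0$, there is a Leray solution $u$ with the initial and boundary values of $u_a$ such that $\sup_{\overline I}\|u-u_a\|\le C\e^{1/2}$. The constants $\e_0$ and $C$ do not depend on $h$.
\end{lemma}
\begin{proof}
Let $\mathsf P_\e$ be the $L^2$-orthogonal projector onto the Stokes eigenfunctions with eigenvalue at most $\e^{-2}$. Let $r$ be a Galerkin solution of \eqref{eqr} with zero initial value, in a larger span of eigenfunctions. Write $F=f-\cN(u_a)$ and $\ell=\mathsf P_\e r$. Then $\|r-\ell\|\le\e\|\nabla r\|$. By \eqref{hardy},
\begin{equation}\label{hh}
\||h|\,v\|\le C_0\|v\|+\tfrac14\|\nabla v\|,\qquad v\in V .
\end{equation}
Test \eqref{eqr} with $r$ and use $\int(r\cdot\nabla)h\cdot r=-\int(r\cdot\nabla)r\cdot h$. We get
\begin{equation}\label{en}
\frac12\frac d{dt}\|r\|^2+\frac34\|\nabla r\|^2+\frac1\e\int(\ell\cdot\nabla)w\cdot\ell\le C\|r\|\|\nabla r\|+\|F\|_{V'}\|\nabla r\| .
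\end{equation}

Let $\mathsf M$ be the symmetric part of $\nabla\pa_\theta^{-1}w$. Set $Q=\e\int\ell\cdot\mathsf M\ell$ and $\psi=\mathsf P_\e(\mathsf M\ell)$. Then $\|\psi\|+\e\|\nabla\psi\|\le C\|r\|$, and
\[
Q'=\frac1\e\int(\ell\cdot\nabla)w\cdot\ell+O(\e\|r\|^2)+2\e\int\pa_tr\cdot\psi .
\]
We bound the last term by testing \eqref{eqr} with $\e\psi$.
\begin{itemize}
\item The viscous term and the two terms containing $\e^{-1}w$ are at most $C\|r\|\|\nabla r\|$.
\item By \eqref{hh}, the two terms containing $h$ are at most $C\e\|\nabla r\|\|\nabla\psi\|\le C\|r\|\|\nabla r\|$.
\item The quadratic term is at most $\e\|r\|_{L^4}^2\|\nabla\psi\|\le C\|r\|\|\nabla r\|^2$.
\item The force contributes at most $C\|F\|_{V'}\|r\|$.
\end{itemize}
For small $\e$, the quantity $\mathcal E=\frac12\|r\|^2+Q$ is comparable to $\|r\|^2$. With \eqref{en} we obtain
\[
\mathcal E'+\big(\tfrac12-C\|r\|\big)\|\nabla r\|^2\le C\mathcal E+C\|F\|_{V'}^2 .
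\]
As long as $C\|r\|\le1/4$, Gronwall's lemma gives $\|r\|^2+\int\|\nabla r\|^2\le C\e$. For small $\e$ this bound therefore holds on all of $\overline I$. It passes to the Galerkin limit.
\end{proof}

\subsection{Proof of the main controllability results}
\begin{proposition}\label{approx}
Let $u_0\in V\cap C^\infty(\overline\Omega)$ and $u_1\in\mathcal V$. For every small $\tau$, there are $g\in\cU_\iota((0,\tau))$ and a Leray solution with $u(0)=u_0$ and $\|u(\tau)-u_0-u_1\|\le C\tau$.
\end{proposition}
\begin{proof}
Take $U$ and the $q_j$ from Proposition~\ref{flush}. Choose $t_*>0$ before the time supports of the $q_j$ and of the trace of $U$. On $[0,t_*]$ let $u=U$.

On $I=(t_*,\tau)$, Proposition~\ref{stream} gives $w$, $C_0$ and $u^\e$. For each $\e$, apply Proposition~\ref{relax} to $u^\e$ with $\eta=\min(\eta_0/2,\e^{1/2})$. The field $u_a=u^\e+b$ has trace in $\cU_\iota(I)$ and equals $U$ near the ends of $I$. It satisfies the hypotheses of Lemma~\ref{stab} with the constant $C_0+1$. For $\e$ small, we get $\|u(\tau)-U(\tau)\|\le\tau$.
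\end{proof}

\begin{proof}[Proof of Theorems~\ref{thT} and~\ref{thN}]
Start with $g=0$. A Leray solution belongs to $V$ at almost every time. Restarting from such a time and using (F4), we reach a smooth state $u(t_1)\in V$ with $t_1<T/4$.

Given $\eta>0$, choose $u_1\in\mathcal V$ with $\|u(t_1)+u_1-\bar u(t_1)\|<\eta$. Proposition~\ref{approx}, started at $t_1$, gives $t_2<T/3$ with $\|u(t_2)-\bar u(t_2)\|<2\eta$.

Take $g=0$ again. The energy inequality for $u-\bar u$ gives $\int_{t_2}^{T/2}\|u-\bar u\|_V^2\le C\eta^2$, where $C$ depends only on $\bar u$ and $T$. If $\eta$ is small, there is thus $t_0\in(t_2,T/2)$ with $\|u(t_0)-\bar u(t_0)\|_V\le\delta_0$. From time $t_0$ we apply Proposition~\ref{local}. The resulting control belongs to $\cU_\iota((0,T))$, and $u(T)=\bar u(T)$.
\end{proof}

\section{Further results, remarks and open problems}\label{s7}
\subsection{Approximate controllability to arbitrary states}
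Let $f=0$. With either class of controls, the states reachable from any $u_0$ at time $T$ are dense in $H$. Indeed, we bring the fluid to rest at time $T/2$, wait, and apply Proposition~\ref{approx} on $(T-\tau,T)$.

\subsection{The role of the nonlinearity}
Theorem~\ref{thN} is false for the Stokes system. In the unit disc, let $\lambda$ be a positive zero of the Bessel function $J_1$. Then $\varphi_0=J_1(\lambda|x|)x^\perp/|x|$ is a Stokes eigenfunction with zero pressure, and $\cO\varphi_0$ is tangent. By \eqref{dual}, $\int u(t)\cdot\varphi_0=e^{-\lambda^2t}\int u_0\cdot\varphi_0$ for every normal control.

\subsection{Open problems}
For $d=3$, the proof of Theorem~\ref{thT} uses both tangential components.
\begin{ques}
Is it enough to slide the wall in one prescribed tangential direction?
\end{ques}
Our global step works in the energy space, and Lemma~\ref{runge} gives no estimate.
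\begin{ques}
For $d=3$ and smooth $u_0$, can the controlled solution be chosen smooth for $t>0$? How does the cost depend on $T$ and $\|u_0\|$?
\end{ques}

\appendix
\section{Appendix}
\subsection{Moments of the travelling waves}\label{A1}
Write $\beta=\sqrt{k^2+i}=\alpha+i\gamma$. Then $\gamma>0$, $\gamma^2=\alpha^2-k^2$ and $|\beta+k|^2=2\alpha(\alpha+k)$. For $\psi=Ae^{-kZ}+Be^{-\beta Z}$, the field \eqref{psi} satisfies $\av{(W\cdot\nu)W_{\tan}}=\mathsf R\,\xi/(2k^2)$, where
\[
\mathsf R=-\im(\bar\psi\psi')=\im\big(\bar AB(\beta-k)e^{-(k+\beta)Z}\big)+\gamma|B|^2e^{-2\alpha Z}.
\]
For $\iota=0$ we have $(A,B)=(\beta,-k)$, and
\[
\int_0^\infty\mathsf R\,dZ=\frac{k^2\gamma}{2\alpha}-k\im\frac{\bar\beta(\beta-k)}{\beta+k}=\frac{k^2\gamma}{2\alpha}-\frac{k\gamma(k\alpha-\gamma^2)}{\alpha(\alpha+k)}=\frac{k\gamma(\alpha-k)(2\alpha+k)}{2\alpha(\alpha+k)}>0 .
\]
For $\iota=1$ we have $(A,B)=(-1,1)$, and
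\[
\int_0^\infty Z\,\mathsf R\,dZ=\frac\gamma{4\alpha^2}-\im\frac{\beta-k}{(\beta+k)^2}=\frac\gamma{4\alpha^2}-\frac{\gamma(2k-\alpha)}{2\alpha^2(\alpha+k)}=\frac{3\gamma(\alpha-k)}{4\alpha^2(\alpha+k)}>0 .
\]

\subsection{The streaming velocity}\label{A2}
Different frequencies do not interact in the mean \eqref{meanF}, so we treat one index $j$. Let $n=4^j$, $\beta=\beta_j$, $E=e^{-\beta Z}$ and $\mathsf v=\nabla_\pa q_j$. The corresponding parts of $w+B_0$ and of $N$ are
\[
\sqrt n\,\re\big(e^{in\theta}(1-E)\big)\,\mathsf v\qquad\text{and}\qquad-\sqrt n\,\re\Big(e^{in\theta}\Big(Z-\frac{1-E}\beta\Big)\Big)\dv_\pa\mathsf v .
\]
Since $\beta/\bar\beta=i$, their contribution to \eqref{meanF} is
\[
\frac n2\big(|E|^2-2\re E\big)\nabla_{\mathsf v}\mathsf v-\frac n2\re\big((\beta Z-i)E\big)(\dv_\pa\mathsf v)\mathsf v .
\]
From $\beta^2=in$ we get
\[
\int_0^\infty Z|E|^2\,dZ=\frac1{2n},\qquad\int_0^\infty ZE\,dZ=\frac1{in},\qquad\int_0^\infty Z(\beta Z-i)E\,dZ=\frac{2-i}{in}.
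\]
The first moment of the contribution is therefore $\frac14\nabla_{\mathsf v}\mathsf v+\frac12(\dv_\pa\mathsf v)\mathsf v=-S(q_j)$. For $d=2$, \eqref{S} is Rayleigh's law $S=-\frac34\mathsf v\mathsf v'$.

\end{document}
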